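\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Fbdry}{\partial_F G}
\newcommand{\bs}{\backslash}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{nntheorem}{Theorem}
\newtheorem{maintheorem}{Theorem}

\title[Chabauty limits and boundary stabilizers]{Amenability of Chabauty limits and of boundary stabilizers in totally disconnected locally compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a totally disconnected locally compact group in which a sequence of amenable subgroups converges, in the Chabauty topology, to a non-amenable subgroup.
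In particular, a relatively amenable subgroup need not be amenable.
This answers two questions of Caprace and Monod.
On the other hand, we show that a generic point of the Furstenberg boundary of a second countable totally disconnected locally compact group has an amenable stabilizer.
It follows that the reduced crossed product of this boundary is simple if and only if the action is free, whether or not the group is exact.
\end{abstract}

\maketitle

\section{Introduction}
A discrete group acts on its Furstenberg boundary with amenable stabilizers.
This is the link between boundary actions and reduced group $\mathrm{C}^*$-algebras: representations induced from the stabilizers are weakly contained in the regular representation.
It underlies the theorem of Kalantar and Kennedy (\cite{KK}) and of Breuillard, Kalantar, Kennedy, and Ozawa (\cite{BKKO}) that a discrete group is $\mathrm{C}^*$-simple precisely when this action is free.

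Part of this theory is now available for locally compact groups.
Caprace, Le Boudec, and Matte Bon found topologically free boundaries for many non-discrete groups, among them the Neretin groups (\cite{CLBMB}).
Le Boudec and Tsankov proved that the stabilizers vary continuously over the Furstenberg boundary $\Fbdry$ (\cite{LBT}).
Building on this, Arimoto obtained the following result.

\begin{nntheorem}[{See \cite[Theorems 1 and 2]{Arimoto}}]
Let $G$ be a second countable totally disconnected locally compact group.
If $G \curvearrowright \Fbdry$ is free, then $C(\Fbdry) \rtimes_r G$ is simple.
The converse holds if $G$ is exact.
\end{nntheorem}

The exactness assumption gets around a basic difficulty.
In the non-discrete case, the usual argument only shows that a stabilizer in $\Fbdry$ is \emph{relatively amenable}, that is, it fixes a point in every non-empty compact convex $G$-space.
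This notion was introduced by Caprace and Monod in 2014, and they raised two questions (\cite{CM}; see also the first section of their problem list \cite{CMlist}).
\begin{enumerate}[(i)]
\item Is every relatively amenable closed subgroup of a locally compact group amenable?
\item Is every Chabauty limit of amenable closed subgroups amenable?
\end{enumerate}
A positive answer to (i) would give one to (ii).
Caprace and Monod answered both questions positively for a large class of ambient groups, which contains all discrete groups, all connected groups, and all groups that are amenable at infinity, and which has many permanence properties.
Wesolek exhibited a large subclass that is closed under extensions (\cite{Wesolek}).
To our knowledge, both questions have remained open in general.
Our main result answers them in the negative.

\begin{maintheorem}[See Theorem \ref{main} and Corollary \ref{relative}]\label{A}
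There is a compactly generated, unimodular, totally disconnected locally compact group $G$ with a sequence of finitely generated, discrete, elementary amenable subgroups that converges in the Chabauty topology to a discrete non-amenable subgroup.
In particular, $G$ has a relatively amenable closed subgroup that is not amenable.
\end{maintheorem}

Thus relative amenability alone cannot give the amenability of boundary stabilizers.
We show by a different argument that most of them are amenable nevertheless, and this suffices to remove exactness from Arimoto's theorem.

\begin{maintheorem}[See Theorem \ref{generic} and Corollary \ref{simple}]\label{B}
Let $G$ be a second countable totally disconnected locally compact group.
The points of $\Fbdry$ with amenable stabilizer form a comeager set.
Moreover, $C(\Fbdry) \rtimes_r G$ is simple if and only if $G \curvearrowright \Fbdry$ is free.
\end{maintheorem}

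We do not know whether \emph{every} point of $\Fbdry$ has an amenable stabilizer.

The non-amenable subgroup in Theorem \ref{A} comes from a permutation group $H$ built from infinitely many nested stages.
The generators of each stage act at two different places, and they interact only because one element of the preceding stage joins these places.
Multiplying a generator of $H$ by an element $f_n$ breaks this connection at stage $n$, and the resulting group is elementary amenable.
A single involution $s$ takes part in the connections of all stages.
It is the only generator that fails to normalize a certain profinite group containing the $f_n$, and this is why everything fits into a locally compact group in which $f_n \to 1$.
The price is that almost invariance under $s$ has to be passed down through infinitely many stages with a summable loss.
This is done in Lemmas \ref{boost} and \ref{gate}.

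The construction uses P.~Hall's wreath powers (\cite{Hall}), the idea of B.~H.~Neumann and H.~Neumann of storing many generators in the coordinates of one element (\cite{NN}), and Kassabov's expanding generating sets of symmetric groups (\cite{Kassabov}).
Lemma \ref{boost} is a finitary argument of de Finetti type.
The proof of Theorem \ref{B} combines the theorem of Le Boudec and Tsankov with Day's convexity trick and Baire's theorem.
For related uses of boundaries and generic stabilizers in the setting of discrete groups and \'etale groupoids, see \cite{KKLRU}, \cite{BK}, and \cite{Boldrini}.

\section{Preliminaries}
\subsection{The Chabauty topology and relative amenability}\label{chabauty}
All locally compact groups below are second countable.
The set $\Sub(G)$ of closed subgroups of $G$ is compact and metrizable in the \textbf{Chabauty topology}.
A sequence $(H_n)$ converges to $H$ if and only if every element of $H$ is a limit of elements $h_n \in H_n$, and every accumulation point of a sequence of elements $h_n \in H_n$ lies in $H$.

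A closed subgroup of $G$ is \textbf{relatively amenable} if it fixes a point in every non-empty compact convex $G$-space.
If $H_n \to H$ and $H_n$ fixes a point $x_n$ of a compact $G$-space, then $H$ fixes every accumulation point of $(x_n)$.
Hence a limit of amenable subgroups is relatively amenable.

\subsection{The Furstenberg boundary}\label{boundary}
The \textbf{Furstenberg boundary} $\Fbdry$ is the universal minimal strongly proximal compact $G$-space.
We use the following facts.
\begin{enumerate}[(F1)]
\item There is a continuous $G$-map from $\Fbdry$ to every non-empty compact convex $G$-space. The only such map to $\Prob(\Fbdry)$ is $x \mapsto \delta_x$ (\cite[Section 4]{Furstenberg}).
\item The map $\Fbdry \ni x \mapsto G_x \in \Sub(G)$ is continuous (\cite[Corollary 1.3]{LBT}). In particular, $\{x \mid G_x \cap U \neq \emptyset\}$ is open when $U \subset G$ is open, and clopen when $U$ is compact and open.
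\end{enumerate}
We write $C_{\mathrm b}^{\mathrm{lu}}(G)$ for the algebra of bounded functions on $G$ on which left translation acts continuously in norm.
The group $G$ is amenable if and only if this algebra has a left invariant state.
If $G$ is totally disconnected, the union of the subalgebras $\ell^\infty(K \bs G)$ over the compact open subgroups $K$ is dense in it.

\subsection{Almost invariant vectors}
Let $\Lambda$ be an abstract group, acting on $\ell^2(\Lambda)$ by left translation.
A \textbf{finite unit vector on $\Lambda$} is a finitely supported $\xi \in \ell^2(\Lambda)$ of norm one, and $N(\xi)$ denotes the size of its support.
It is \textbf{$(E,\eps)$-invariant} if $\|g\xi - \xi\| \leq \eps$ for all $g \in E$.

\begin{lemma}\label{push}
Let $\Lambda_0 < \Lambda$ be a subgroup and $\rho \colon \Lambda_0 \to \Lambda'$ a homomorphism.
For every finite unit vector $\xi$ on $\Lambda$ there is a finite unit vector $\eta$ on $\Lambda'$ with $N(\eta) \leq N(\xi)$ and $\|\rho(g)\eta - \eta\| \leq \|g\xi - \xi\|$ for all $g \in \Lambda_0$.
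\end{lemma}

\begin{proof}
A choice of coset representatives gives a map $q \colon \Lambda \to \Lambda'$ with $q(gh) = \rho(g)q(h)$ for $g \in \Lambda_0$ and $h \in \Lambda$.
Put $\eta(h') = \|\xi|_{q^{-1}(h')}\|$ and use the triangle inequality on each fiber.
\end{proof}

Let $\Sym(M)$ be the symmetric group of $\{0,\ldots,M-1\}$, and let $z$ be the transposition $(0\ 1)$.
Kassabov (\cite{Kassabov}) proved that the groups $\Sym(M)$ have generating sets of bounded size whose Kazhdan constants are bounded away from zero.
Adding $z$ to these sets, we obtain the following statement.
The constants $k$ and $c$ are fixed from now on.

\begin{theorem}[Kassabov]\label{kassabov}
There are constants $k, c \geq 1$ such that every $\Sym(M)$, $M \geq 2$, contains a $k$-tuple $S(M) = (\gamma_1,\ldots,\gamma_k)$ with $\gamma_1 = z$ and
\[
\max_{\gamma \in \Sym(M)} \|\gamma\xi - \xi\| \leq c \max_{1 \leq i \leq k} \|\gamma_i\xi - \xi\|
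\]
for every vector $\xi$ in every unitary representation of $\Sym(M)$.
\end{theorem}

\subsection{A self-similar set and wreath powers}
Let $\mathcal I$ be the set of finite words over $\Z$, including the empty word.
Let $\mathcal J$ be the set of infinite words over $\Z$ that are eventually $0$; its elements are called \textbf{gates}.
We order $\mathcal I \sqcup \mathcal J$ lexicographically, with every finite word preceding its extensions.
Put
\[
Q = \F_2 \times \F_2 \times \bigoplus_{n \geq 1} \F_2,
\]
write its elements as $(\alpha,\beta,\chi)$ with $\chi = (\chi_n)_n$, and let $\mathbf e_n$ be the standard basis of the last factor.
Let $X$ be the countable set of finitely supported functions $x$ on $\mathcal I \sqcup \mathcal J$ with $x(\mathcal I) \subset \N = \{0,1,\ldots\}$ and $x(\mathcal J) \subset Q$.
The zero function is denoted by $0$.
Define $Y$ in the same way, but without the empty word.
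Then
\[
X = \N \times Y, \qquad Y = \{ (y_j)_{j \in \Z} \in X^{\Z} \mid y_j = 0 \text{ for almost all } j \},
\]
where $y_j(v) = y(jv)$.
We call $i$ the \textbf{site} of $(i,y) \in X$, and $y_j$ the \textbf{$j$-th block} of $y \in Y$.

We use the following permutations.
\begin{itemize}
\item The group $\Sym(M)$ acts on $X$ by permuting the first $M$ sites.
\item For $g \in \Sym(Y)$ and $i \in \N$, the permutation $g^{(i)} \in \Sym(X)$ acts as $g$ on $\{i\} \times Y$ and trivially elsewhere.
\item The shift $t \in \Sym(Y)$ is given by $(ty)_j = y_{j-1}$.
\item A \textbf{prefix} for $j \in \Z$ is a finitely supported sequence $a = (a_i)_{i<j}$ in $X$. For $h \in \Sym(X)$, the permutation $[h]_{j,a} \in \Sym(Y)$ replaces $y_j$ by $hy_j$ if $(y_i)_{i<j} = a$, and fixes $y$ otherwise.
\end{itemize}
We abbreviate $[h]_j = [h]_{j,0}$ and $[h] = [h]_0$, so that $[h]_j = t^j[h]t^{-j}$.

\begin{lemma}\label{wreath}
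Let $A, B < \Sym(X)$ be elementary amenable and let $O \subset X$ be $A$-invariant.
For a prefix $a$, put $A_a = A$ if all entries of $a$ lie in $O$, and $A_a = B$ otherwise.
Then $t$ and all the elements $[h]_{j,a}$ with $h \in A_a$ generate an elementary amenable group.
\end{lemma}

\begin{proof}
For fixed $j$, these elements generate a group $W_j \cong \bigoplus_a A_a$.
If $i<j$, then $W_i$ permutes the prefixes for $j$ and preserves the set of those with all entries in $O$.
Hence $W_i$ normalizes $W_j$.
The group generated by all $W_j$ is therefore the increasing union of the elementary amenable groups $W_l W_{l-1} \cdots W_{-l}$, and it is normalized by $t$.
\end{proof}

Let $\mathbf 0$ be the gate $000\cdots$.
For $\pi \in \Sym(Q)$, let $\hat\pi \in \Sym(X)$ apply $\pi$ to $x(\mathbf 0)$ if $x(v) = 0$ for all $v < \mathbf 0$, and fix $x$ otherwise.
The map $\pi \mapsto \hat\pi$ is a homomorphism, and the definitions give
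\begin{equation}\label{selfsimilar}
\hat\pi = [\hat\pi]^{(0)}.
\end{equation}

\section{Main theorems and their proofs}
We first construct the counterexample, and then turn to the Furstenberg boundary.

\begin{theorem}\label{main}
There are a compactly generated, unimodular, totally disconnected locally compact group $G$, a compact open subgroup $K$, a finite subgroup $\Gamma_1$, elements $s, u_1 \in G$, and a sequence $f_n \to 1$ in $K$ with the following properties.
\begin{enumerate}[(i)]
\item The group $H = \langle \Gamma_1, s, u_1 \rangle$ is not amenable.
\item The groups $H_n = \langle \Gamma_1, s, f_nu_1 \rangle$ are elementary amenable.
\item The groups $H$ and $H_n$ intersect $K$ trivially.
\end{enumerate}
\end{theorem}

Non-amenability will follow from two lemmas on almost invariant vectors.
The first one turns moderate invariance under a symmetric group and one further element into arbitrarily good invariance under an arbitrary finite list.
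For a list $E = (e_1,\ldots,e_m)$ in $\Sym(Y)$ and an integer $L \geq 1$, put
\[
u(E,L) = \prod_{r=1}^m \prod_{i \in \Sigma_r} e_r^{(i)} \in \Sym(X), \qquad \Sigma_r = \Sigma_r(L) = \{(r-1)L+2, \ldots, rL+1\}.
\]
Note that $u(E,L)$ is trivial on the sites $0$ and $1$.

\begin{lemma}\label{boost}
Let $M \geq 8mL^2$ and $\eps \leq 1/100$.
Let $\xi$ be a finite unit vector on $\Sym(X)$ that is $(\Sym(M) \cup \{u(E,L)\},\eps)$-invariant.
Then there is an $(E,3/\sqrt L)$-invariant finite unit vector $\eta$ on $\Sym(Y)$ such that $N(\eta) \leq L^m(M!)^2N(\xi)$ and
\[
\|g\eta - \eta\| \leq \|g^{(0)}\xi - \xi\| + 24\eps \quad \text{for all } g \in \Sym(Y).
\]
\end{lemma}

\begin{proof}
Write $u = u(E,L)$, and let $P$ be the average over $\Sym(M)$, a projection on $\ell^2(\Sym(X))$.
For $\mathbf j \in \{1,\ldots,L+1\}^m$, say that an element of $\Sym(Y)^M < \Sym(X)$ has \emph{type} $\mathbf j$ if, for each $r$, it acts as $e_r$ on $j_r$ sites and as $e_r^{-1}$ on $j_r$ sites, all these sites being distinct, and it acts trivially on the remaining sites.
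Elements $h$ of type $\mathbf j$ are conjugate under $\Sym(M)$, so $T_{\mathbf j} = PhP$ depends only on $\mathbf j$.

Let $\mathbf j \in \{1,\ldots,L\}^m$.
Choose an involution $\sigma \in \Sym(M)$ that exchanges, for each $r$, exactly $j_r$ sites of $\Sigma_r$ with sites outside $\bigcup_r \Sigma_r$, and fixes the rest.
Then $u\sigma u^{-1}\sigma$ has type $\mathbf j$ and moves $\xi$ by at most $4\eps$.
Since $\|P\xi - \xi\| \leq \eps$, we get $\|T_{\mathbf j}\xi - \xi\| \leq 6\eps$.
Hence the vector
\[
\xi' = L^{-m} \sum_{\mathbf j \in \{1,\ldots,L\}^m} T_{\mathbf j}\xi
\]
satisfies $P\xi' = \xi'$ and $\|\xi' - \xi\| \leq 6\eps$, and its support has size at most $L^m(M!)^2N(\xi)$.

Put $g_r = e_r^{(0)}(e_r^{-1})^{(1)}$, and let $\mathbf j'$ be obtained from $\mathbf j$ by increasing $j_r$ by one.
If $h$ has type $\mathbf j$, then $Pg_rT_{\mathbf j}$ is the average of $Pg_r\gamma h\gamma^{-1}P$ over $\gamma \in \Sym(M)$.
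The element $g_r\gamma h\gamma^{-1}$ has type $\mathbf j'$ unless $\gamma$ sends one of the at most $2mL$ sites used by $h$ to $0$ or $1$.
This happens for a proportion at most $4mL/M$ of all $\gamma$.
Therefore $\|Pg_rT_{\mathbf j} - T_{\mathbf j'}\| \leq 8mL/M \leq 1/L$.
Averaging over $\mathbf j$ and telescoping in $j_r$, we obtain $\|Pg_r\xi' - \xi'\| \leq 3/L$.
The unit vector $\xi'' = \xi'/\|\xi'\|$ thus satisfies $\|\xi'' - \xi\| \leq 12\eps$ and
\[
\|g_r\xi'' - \xi''\|^2 = 2\operatorname{Re}\langle \xi'' - Pg_r\xi'', \xi'' \rangle \leq \frac{6}{L\|\xi'\|} \leq \frac 9L.
\]
Apply Lemma \ref{push} to $\xi''$ and the projection $\Sym(Y)^M \to \Sym(Y)$ onto the site $0$.
\end{proof}

The second lemma is the heart of the argument.
It recovers invariance under the $\gamma_i$ from invariance under their conjugates by an element built from $s$, with an arbitrarily small loss in the invariance under $s$ itself.

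\begin{lemma}\label{gate}
For every $\eps > 0$ there is an integer $D \geq 1$ with the following property.
Let $\gamma_1,\ldots,\gamma_k,u,s,\tau \in \Sym(X)$ satisfy $\gamma_1(0) \neq 0$ and $s^2 = \tau^2 = 1$.
Put $w = [s\tau s]$, and let $E$ be the list
\[
[u], \quad [\tau], \quad [\gamma_1], \quad t, \quad w[\gamma_i]_d\,w \quad (1 \leq i \leq k,\ 1 \leq d \leq D).
\]
Let $\eta$ be an $(E,1/D)$-invariant finite unit vector on $\Sym(Y)$ with $\|[s]\eta - \eta\| \leq 1/2$.
Then there is a $(\{\gamma_1,\ldots,\gamma_k,u\},\eps)$-invariant finite unit vector $\xi$ on $\Sym(X)$ with
\[
N(\xi) \leq D\,N(\eta), \qquad \|s\xi - \xi\| \leq \|[s]\eta - \eta\| + \eps.
\]
\end{lemma}

\begin{proof}
Suppose that for every $D$ there are permutations and a vector $\eta_D$ for which the statement fails.
Let $F$ be the free group on the letters $t,\gamma_1,\ldots,\gamma_k,u,s,\tau$.
The $D$-th counterexample gives a homomorphism $\rho_D \colon F \to \Sym(Y)$, which sends $t$ to the shift and every other letter $h$ to $[h]$.
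Along a subsequence, the positive definite functions $g \mapsto \langle \rho_D(g)\eta_D, \eta_D \rangle$ converge pointwise.
Let $\pi$ be the GNS representation of the limit, with cyclic unit vector $\eta$.
Every element of $\bigcap_D \ker\rho_D$ acts trivially in $\pi$.

For a letter $h \neq t$, write $h_j = \pi(t^jht^{-j})$, and write $\gamma_{i,j}$ when $h = \gamma_i$.
Put $z_j = \gamma_{1,j}$ and $w = s_0\tau_0s_0$.
Then $s_0^2 = \tau_0^2 = w^2 = 1$ and $\theta := \|s_0\eta - \eta\| \leq 1/2$.
The vector $\eta$ is fixed by $\pi(t)$, $u_0$, $\tau_0$, all $z_j$, and all $w\gamma_{i,d}w$ with $d \geq 1$.

Let $\Lambda$ be the group generated by all $h_j$ with $h \neq t$ and $j \geq 0$.
In each counterexample, the corresponding permutations are supported in $Y_0 = \{y \in Y \mid y_i = 0 \text{ for } i<0\}$, and $[\gamma_1]_{-1}Y_0 \cap Y_0 = \emptyset$ because $\gamma_1(0) \neq 0$.
It follows that
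\begin{equation}\label{commute}
z_{-1}\Lambda z_{-1}^{-1} \text{ commutes with } \Lambda.
\end{equation}

Let $R_j$ be the projection onto the vectors fixed by $B_j = \langle \gamma_{i,d} \mid 1 \leq i \leq k,\ d \geq j \rangle$.
Then $R_j \leq R_{j+1} = \pi(t)R_j\pi(t)^{-1}$.
Since $\pi(t)\eta = \eta$, the norm of $R_j\eta$ does not depend on $j$, and so neither does the vector $\zeta := R_j\eta$.
In particular, $\zeta$ is fixed by $z_{-1} \in B_{-1}$.
Hence the projection $R = z_{-1}R_0z_{-1}^{-1}$ satisfies $R\eta = \zeta$.
By \eqref{commute}, $R$ commutes with $\Lambda$.

Put $\omega = \eta - \zeta = (1-R)\eta$.
As $R$ commutes with $\Lambda$, the vector $\zeta$ is fixed by $u_0$, the vector $\omega$ is fixed by $\tau_0$ and by $wB_1w$, and
\begin{equation}\label{pythagoras}
\theta^2 = \|s_0\zeta - \zeta\|^2 + \|s_0\omega - \omega\|^2.
\end{equation}
Now $w\omega$ is fixed by $B_1$, while $R_1\omega = 0$.
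Thus $w\omega \perp \omega$, and
\[
\sqrt2\,\|\omega\| = \|w\omega - \omega\| = \|\tau_0s_0\omega - s_0\omega\| \leq 2\|s_0\omega - \omega\|.
\]
Together with \eqref{pythagoras}, this gives $\|\omega\|^2 \leq 2\theta^2 \leq 1/2$, so that $\zeta \neq 0$, and
\[
\|s_0\zeta - \zeta\|^2 \leq \theta^2 - \tfrac12\|\omega\|^2 \leq \theta^2(1 - \|\omega\|^2) = \theta^2\|\zeta\|^2.
\]
So the unit vector $\zeta/\|\zeta\|$ is fixed by $\gamma_{1,0},\ldots,\gamma_{k,0},u_0$ and is moved by $s_0$ by at most $\theta$.

Choose $a \in \mathbb CF$ such that $\pi(a)\eta$ is a unit vector within $\eps/3$ of $\zeta/\|\zeta\|$.
Along the subsequence, $\|\rho_D(b)\eta_D\| \to \|\pi(b)\eta\|$ for every $b \in \mathbb CF$.
Hence, for large $D$ in the subsequence, the normalization $\zeta_D$ of $\rho_D(a)\eta_D$ is $(\{[\gamma_1],\ldots,[\gamma_k],[u]\},\eps)$-invariant and satisfies
\[
\|[s]\zeta_D - \zeta_D\| \leq \|[s]\eta_D - \eta_D\| + \eps, \qquad N(\zeta_D) \leq D\,N(\eta_D).
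\]
Lemma \ref{push}, applied to the homomorphism $[h] \mapsto h$, now yields a vector $\xi$ as in the statement.
This contradicts the choice of $\eta_D$.
\end{proof}

We can now define the group $H$.
We first fix the numerical parameters.
For $n \geq 1$, put $\eps_n = 2^{-n}/100$, let $D_n$ be the integer that Lemma \ref{gate} gives for $\eps = \eps_{n+1}/c$, and put $m_n = kD_n + 4$ and $L_n = 9D_n^2$.
Choose integers $M_n$ inductively so that
\begin{equation}\label{parameters}
M_n \geq 8m_nL_n^2, \qquad M_n \geq n\prod_{l<n} C_l, \qquad \text{where } C_l = D_lL_l^{m_l}(M_l!)^2.
\end{equation}
Put $\Gamma_n = \Sym(M_n) < \Sym(X)$.

Let $s,\kappa,\tau_n \in \Sym(X)$ be the involutions $\hat\pi$ for which $\pi(\alpha,\beta,\chi)$ equals
\[
(\alpha+1,\beta,\chi), \qquad (\alpha,\beta+\alpha,\chi), \qquad (\alpha,\beta,\chi+\alpha\mathbf e_n),
\]
respectively.
The point $p_n = s\tau_ns(0) \in X$ takes the value $(0,0,\mathbf e_n)$ at the gate $\mathbf 0$ and vanishes elsewhere.
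For $d \geq 1$, let $a(n,d)$ be the prefix for $d$ whose entry in position $0$ is $p_n$ and whose other entries are $0$.
Then
\begin{equation}\label{conjugate}
[\gamma]_{d,a(n,d)} = [s\tau_ns]\,[\gamma]_d\,[s\tau_ns] \quad \text{for } \gamma \in \Sym(X).
\end{equation}
We want permutations $u_n \in \Sym(X)$ such that $u_n = u(E_n,L_n)$, where $E_n$ is the following list of length $m_n$:
\begin{equation}\label{list}
[u_{n+1}], \quad [\tau_n], \quad [z], \quad t, \quad [\gamma]_{d,a(n,d)} \quad (\gamma \in S(M_{n+1}),\ 1 \leq d \leq D_n).
\end{equation}
To solve this recursion, let $v_n$ be the permutation $u(E_n,L_n)$ with the first entry of $E_n$ replaced by the identity, and let
\[
\iota_n(h) = \prod_{i \in \Sigma_1(L_n)} [h]^{(i)} \quad \text{for } h \in \Sym(X).
\]
The endomorphism $\iota_n$ preserves disjointness of supports, and $v_n$ and $\iota_n(h)$ always have disjoint supports.
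Hence the factors of
\begin{equation}\label{product}
u_n := v_n \cdot \iota_n(v_{n+1}) \cdot \iota_n\iota_{n+1}(v_{n+2}) \cdots
\end{equation}
have pairwise disjoint supports.
So $u_n$ is a well-defined permutation, and $u_n = v_n\iota_n(u_{n+1}) = u(E_n,L_n)$ as required.
Put $H = \langle \Gamma_1, s, u_1 \rangle < \Sym(X)$.

\begin{proposition}\label{nonamenable}
The group $H$ is not amenable.
\end{proposition}

\begin{proof}
Suppose that it is.
Then there is a $(\Gamma_1 \cup \{u_1\},\eps_1)$-invariant finite unit vector $\xi_1$ on $\Sym(X)$ with $\|s\xi_1 - \xi_1\| \leq 1/4$.
We construct, by induction, $(\Gamma_n \cup \{u_n\},\eps_n)$-invariant finite unit vectors $\xi_n$ on $\Sym(X)$ with
\[
\|s\xi_n - \xi_n\| \leq \frac14 + 25\sum_{l<n}\eps_l, \qquad N(\xi_n) \leq N(\xi_1)\prod_{l<n}C_l.
\]
Given $\xi_n$, Lemma \ref{boost} provides an $(E_n,1/D_n)$-invariant finite unit vector $\eta$ on $\Sym(Y)$.
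Since $s = [s]^{(0)}$ by \eqref{selfsimilar}, it satisfies
\[
\|[s]\eta - \eta\| \leq \|s\xi_n - \xi_n\| + 24\eps_n \leq 1/2.
\]
By \eqref{conjugate}, $E_n$ is a list of the form considered in Lemma \ref{gate}.
That lemma gives a vector $\xi_{n+1}$ which is $(S(M_{n+1}) \cup \{u_{n+1}\},\eps_{n+1}/c)$-invariant and satisfies the two required estimates.
By Theorem \ref{kassabov}, it is $(\Gamma_{n+1} \cup \{u_{n+1}\},\eps_{n+1})$-invariant.
This completes the induction.

Let $P_n$ be the average over $\Gamma_n$.
Then $\|P_n\xi_n\| \geq 1 - \eps_n$.
On the other hand, the Cauchy--Schwarz inequality on each coset of $\Gamma_n$ and \eqref{parameters} give
\[
\|P_n\xi_n\|^2 \leq \frac{N(\xi_n)}{M_n!} \leq \frac{N(\xi_1)}{n}.
\]
This is a contradiction for large $n$.
\end{proof}

Next we perturb the generator $u_1$.
For $n \geq 1$, put
\[
f_n = \iota_1 \cdots \iota_{n-1}\Bigl( \prod_{i \in \Sigma_2(L_n)} [\kappa]^{(i)} \Bigr), \qquad H_n = \langle \Gamma_1, s, f_nu_1 \rangle.
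\]

\begin{proposition}\label{amenable}
The group $H_n$ is elementary amenable for every $n$.
\end{proposition}

\begin{proof}
Fix $n$.
Repeat the construction of the $u_l$ with one change: in the $n$-th list, replace the second entry $[\tau_n]$ by $[\kappa\tau_n]$.
The prefixes $a(n,d)$ are left as they are.
Denote the resulting lists and permutations by $\tilde E_l$ and $\tilde u_l$.
By \eqref{product}, we have $\tilde u_1 = f_nu_1$ and $\tilde u_{n+1} = u_{n+1}$.
For $1 \leq l \leq n$, put
\begin{align*}
\Pi_l &= \langle \Gamma_l, \tilde u_l, s, \tau_1, \ldots, \tau_{l-1} \rangle < \Sym(X), \\
\Lambda_l &= \langle \tilde E_l, [s], [\tau_1], \ldots, [\tau_{l-1}] \rangle < \Sym(Y).
\end{align*}
Then $\Pi_1 = H_n$, and $\Pi_l < \Lambda_l^{M_l} \rtimes \Gamma_l$ by \eqref{selfsimilar}.
So $\Pi_l$ is elementary amenable whenever $\Lambda_l$ is.
For $l<n$, every generator of $\Lambda_l$ other than $t$ has the form $[h]_{j,a}$ with $h \in \Pi_{l+1}$.
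By Lemma \ref{wreath} with $O = X$, the group $\Lambda_l$ is then elementary amenable whenever $\Pi_{l+1}$ is.
It therefore suffices to treat $\Lambda_n$.

Let $A_0 = \langle z, s, \tau_1, \ldots, \tau_{n-1}, \kappa\tau_n \rangle$.
The generators other than $z$ are supported on the site $0$.
They generate a finite group, since the corresponding permutations of $Q$ involve only finitely many bits.
Hence $A_0$ is finite, and it is supported on the sites $0$ and $1$, where $u_{n+1}$ is trivial.
So $A = \langle A_0, u_{n+1} \rangle$ is the product of a finite group and a cyclic group, and the $A$-orbit $O$ of $0 \in X$ equals its $A_0$-orbit.
Every generator of $A_0$ preserves the condition that $\beta = \chi_n$ at all gates.
The point $0$ satisfies this condition and $p_n$ does not, so $p_n \notin O$.

The group $\Lambda_n$ is generated by $t$, by elements $[h]$ with $h \in A$, and by elements $[\gamma]_{d,a(n,d)}$ with $\gamma \in \Gamma_{n+1}$.
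The zero prefix has all its entries in $O$, and $a(n,d)$ does not.
Lemma \ref{wreath} with $B = \Gamma_{n+1}$ shows that $\Lambda_n$ is elementary amenable.
\end{proof}

It remains to find a locally compact group in which $f_n \to 1$.
A gate $v$ is \textbf{closed} in $x$ if the $\alpha$-coordinate of $x(v)$ is $1$.
Let $v$ be a gate and let $b$ be the restriction of a point of $X$ to the words preceding $v$.
The \textbf{flip} at $(v,b)$ is the involution of $X$ that adds $1$ to the $\beta$-coordinate of $x(v)$ if $x|_{<v} = b$ and $v$ is closed in $x$, and fixes $x$ otherwise.
For example, $\kappa$ is the flip at $(\mathbf 0,0)$.
Flips of $Y$ are defined in the same way, and the flips of $X$ are exactly the permutations $\varphi^{(i)}$ with $\varphi$ a flip of $Y$ and $i \in \N$.

\begin{lemma}\label{flips}
Conjugation by $u_1$, or by an element of $\Gamma_1$, permutes the flips of $X$.
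Conjugation by $s$ or $\kappa$ permutes the flips other than $\kappa$.
\end{lemma}

\begin{proof}
Let $\pi \in \Sym(Q)$.
A flip at $(v,b) \neq (\mathbf 0,0)$ with $v \leq \mathbf 0$ has support disjoint from that of $\hat\pi$.
A flip at $(v,b)$ with $v > \mathbf 0$ is conjugated by $\hat\pi$ to the flip at $(v,\hat\pi b)$.
This proves the second assertion.

Call a permutation of $X$ or $Y$ \emph{good} if conjugation by it permutes the flips.
Each $\tau_n$ is good, by the preceding paragraph and because it commutes with $\kappa$.
Permutations of sites and the shift $t$ are good, and $g^{(i)}$ is good if $g$ is.
Moreover, $[h]_{j,a}$ is good if $h$ is good and no entry of $a$ has a closed gate.
Indeed, flips in earlier blocks, and flips in the block $j$ over a prefix other than $a$, have support disjoint from that of $[h]_{j,a}$.
The flips in the block $j$ over $a$ are permuted since $h$ is good.
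A flip at $(v,b)$ in a later block is conjugated to the flip at $(v,[h]_{j,a}b)$.
Since $p_n$ has no closed gate, it follows that every factor in \eqref{product} is good.

By induction on $l$, the factor $\iota_1\cdots\iota_l(v_{l+1})$ moves only points that are non-zero at the finite words $0^i$ for $0 \leq i \leq l$ and vanish at all other words preceding $0^l$.
Consider the flip at $(v,b)$.
Either $v < 0^i$ for some $i$, or $b$ is defined at every $0^i$ and vanishes at one of them.
In both cases the support of the flip is disjoint from the supports of almost all factors.
So $u_1^{\pm1}$ conjugates this flip as a finite product of good permutations does, and $u_1$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K$ be the closure of the group generated by the flips of $X$, for the topology of pointwise convergence on $\Sym(X)$.
Flips change only the $\beta$-coordinates of closed gates, and each point has finitely many closed gates.
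Hence all orbits of $K$ are finite, and $K$ is a metrizable profinite group.
Let $K_0$ be the closed subgroup generated by the flips other than $\kappa$.
By Lemma \ref{flips}, $K = K_0 \cup \kappa K_0$, so $K_0$ is open in $K$.
By the same lemma, $\Gamma_1$ and $u_1$ normalize $K$, and $s$ normalizes $K_0$.
Therefore
\[
G = \langle K, \Gamma_1, s, u_1 \rangle < \Sym(X)
\]
has a unique group topology for which the inclusion of $K$ is continuous and open.
It is compactly generated, second countable, totally disconnected, and locally compact.
It is unimodular because each generator normalizes a compact open subgroup.

The element $f_n$ is a finite product of flips, and it moves only points with at least $n$ non-zero values.
Hence $f_n \to 1$ in $K$.
Assertions (i) and (ii) are Propositions \ref{nonamenable} and \ref{amenable}.

For (iii), let $\nu_0(x)$ be the number of gates at which $x$ has $\beta \neq 0$, and for $n \geq 1$ let $\nu_n(x)$ be the number of gates at which $\beta \neq \chi_n$.
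These functions are defined on both $X$ and $Y$.
The property of preserving one of them is kept by the operations $g \mapsto g^{(i)}$ and $h \mapsto [h]_{j,a}$, and by products with disjoint supports.
The shift, the permutations of sites, and $s$ preserve all of them.
The element $\tau_l$ preserves $\nu_n$ for $n \neq l$, and $\kappa\tau_n$ preserves $\nu_n$.
Hence $H$ preserves $\nu_0$ and $H_n$ preserves $\nu_n$.

We show that no $g \in K \setminus \{1\}$ preserves any $\nu_n$.
There is an $\F_2$-valued function $\psi$ such that $g$ adds $\psi(v,x|_{<v})$ to the $\beta$-coordinate of each closed gate $v$ of $x$, because permutations of this form include the flips and are stable under products and pointwise limits.
Among the pairs $(v,b)$ with $\psi(v,b) = 1$, choose one for which the support of $b$ has minimal size.
Let $x$ equal $b$ before $v$, equal $(1,0,0)$ at $v$, and vanish after $v$.
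By minimality, $gx$ differs from $x$ only in the $\beta$-coordinate at $v$.
So $\nu_n(gx) = \nu_n(x) + 1$ for all $n \geq 0$, which proves (iii).
\end{proof}

\begin{corollary}\label{relative}
In the group $G$ of Theorem \ref{main}, a subsequence of $(H_n)$ converges to a discrete non-amenable subgroup.
The subgroup $H$ is finitely generated, discrete, relatively amenable, and not amenable.
\end{corollary}

\begin{proof}
By (iii), the groups $H$ and $H_n$ are discrete, hence closed.
Let $H_\infty$ be the limit of a convergent subsequence of $(H_n)$.
It misses the open set $K \setminus \{1\}$, as every $H_n$ does, so it is discrete.
Since $f_nu_1 \to u_1$, it contains $H$ and is not amenable.
It is relatively amenable by Section \ref{chabauty}, and so is its subgroup $H$.
\end{proof}

We now turn to the stabilizers in the Furstenberg boundary.
From here on, $G$ and $K$ no longer refer to the example above.

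\begin{theorem}\label{generic}
Let $G$ be a totally disconnected locally compact group.
Then $G_y$ is amenable for all $y$ in a dense $G_\delta$ subset of $\Fbdry$.
\end{theorem}

\begin{proof}
For a compact open subgroup $K$ and a finitely supported measure $\mu$ on $G$, let $\mu_K \in \ell^1(K \bs G)$ be the image of $\mu$.
Fix $K$, a finite set $F \subset G$, and $\eps > 0$.
For $y \in \Fbdry$ put $F_y = \{f \in F \mid Kf \cap G_y \neq \emptyset\}$; by (F2), this set is locally constant in $y$.
Let $O(K,F,\eps)$ be the set of all $y$ for which some finitely supported probability measure $\mu$ on $G_y$ satisfies
\begin{equation}\label{reiter}
\sum_{f \in F_y} \|(f\mu)_K - \mu_K\|_1 < \eps.
\end{equation}
The term $(f\mu)_K$ depends on $f$ only through $Kf$.
The sum depends on $\mu$ only through $\mu_{K'}$, where $K' = K \cap \bigcap_{f \in F} f^{-1}Kf$.
Hence $O(K,F,\eps)$ is open by (F2).

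To see that it is dense, let $W$ be an open neighborhood of a point $x$.
After shrinking $W$, we may assume that $F_y = F_x$ for $y \in W$ and that
\begin{equation}\label{local}
Ky \cap W \subset K'y \quad \text{for all } y \in W.
\end{equation}
Indeed, consider the finitely many cosets $K'g \subset K$.
If $K'g$ misses $G_x$, then $K'gW \cap W = \emptyset$ for small $W$, by compactness.
If $K'g$ meets $G_x$, then it meets $G_y$ for all $y$ near $x$, and then $K'gy = K'y$.

Fix $x_0 \in \Fbdry$, and embed $C(\Fbdry)$ in $C_{\mathrm b}^{\mathrm{lu}}(G)$ by means of the orbit map of $x_0$.
By (F1), there is a $G_x$-invariant state on $C_{\mathrm b}^{\mathrm{lu}}(G)$ that restricts to $\delta_x$ on $C(\Fbdry)$.
This state is therefore a weak-$*$ limit of finitely supported probability measures $\mu_i$ on $\{g \in G \mid gx_0 \in W\}$.
For $f \in F_x$, the net $(f\mu_i)_K - (\mu_i)_K$ tends to $0$ weakly in $\ell^1(K \bs G)$.
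By Mazur's theorem, some convex combination $\mu$ of the $\mu_i$ satisfies \eqref{reiter} with $F_y = F_x$.

If $gx_0 \in W$ and $f \in F_x$, then $Kf$ meets the stabilizer of $gx_0$, so $Kfgx_0 = Kgx_0$.
Thus, when $\mu$ is split according to the $K$-orbit of $gx_0$, the left side of \eqref{reiter} splits as the corresponding sum.
Passing to one normalized piece, we may assume that the points $gx_0$, for $g$ in the support of $\mu$, lie in a single $K$-orbit.
Pick $g_0$ in the support and put $y = g_0x_0 \in W$.
By \eqref{local}, every $g$ in the support lies in $K'h_gg_0$ for some $h_g \in G_y$.
The measure $\mu' = \sum_g \mu(g)\delta_{h_g}$ on $G_y$ has $(\mu'g_0)_{K'} = \mu_{K'}$.
Right translation does not change the left side of \eqref{reiter}, so $y \in O(K,F,\eps)$.
This proves density.

Let $K$ range over a countable neighborhood basis of $1$, let $F$ range over the finite subsets of a countable dense subset of $G$, and let $\eps$ range over the positive rationals.
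By Baire's theorem, the intersection of the sets $O(K,F,\eps)$ is a dense $G_\delta$.
Let $y$ belong to it.
For every $K$, every $\eps$, and every finite $F' \subset G_y$, there is then a probability measure $\mu$ on $G_y$ with $\|(h\mu)_K - \mu_K\|_1 < \eps$ for all $h \in F'$.
An accumulation point of these measures is a left invariant state on $C_{\mathrm b}^{\mathrm{lu}}(G_y)$.
Hence $G_y$ is amenable.
\end{proof}

\begin{corollary}\label{simple}
Let $G$ be a totally disconnected locally compact group.
Then $C(\Fbdry) \rtimes_r G$ is simple if and only if $G \curvearrowright \Fbdry$ is free.
\end{corollary}

\begin{proof}
Freeness implies simplicity by \cite[Theorem 1]{Arimoto}.
Suppose that the action is not free.
By (F2), the non-empty set $\{y \mid G_y \neq \{1\}\}$ is open.
By Theorem \ref{generic}, it contains a point $y$ with amenable stabilizer.
Let $\pi_y$ be the representation of the full crossed product $C(\Fbdry) \rtimes G$ on $L^2(G/G_y)$ induced from evaluation at $y$ and the trivial representation of $G_y$.
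The latter is weakly contained in the regular representation of $G_y$.
By continuity of induction and induction in stages, $\pi_y$ factors through $C(\Fbdry) \rtimes_r G$.

The proof of \cite[Theorem 3.8]{Arimoto} shows that, for any non-free action on a compact space $Z$ with continuous stabilizer map, this induced representation annihilates a non-zero element of $C_c(G,C(Z))$.
(Amenability of the action is used there only to pass to the reduced crossed product.)
By (F2), this applies to $Z = \Fbdry$.
So the kernel of $\pi_y$ is a non-zero proper ideal of $C(\Fbdry) \rtimes_r G$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Arimoto}
R.~Arimoto, \emph{Simplicity of crossed products of the actions of totally disconnected locally compact groups on their boundaries}, arXiv:2312.15754.

\bibitem{Boldrini}
P.~Boldrini, \emph{A characterization of simplicity of reduced groupoid $\mathrm{C}^*$-algebras}, arXiv:2609.21553.

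\bibitem{BK}
T.~Bray and M.~Kennedy, \emph{Simplicity of reduced crossed products}, arXiv:2608.17025.

\bibitem{BKKO}
E.~Breuillard, M.~Kalantar, M.~Kennedy, and N.~Ozawa, \emph{$\mathrm{C}^*$-simplicity and the unique trace property for discrete groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{126} (2017), 35--71.

\bibitem{CLBMB}
P.-E.~Caprace, A.~Le Boudec, and N.~Matte Bon, \emph{Piecewise strongly proximal actions, free boundaries and the Neretin groups}, Bull. Soc. Math. France \textbf{150} (2022), 773--795.

\bibitem{CM}
P.-E.~Caprace and N.~Monod, \emph{Relative amenability}, Groups Geom. Dyn. \textbf{8} (2014), 747--774.

\bibitem{CMlist}
P.-E.~Caprace and N.~Monod, \emph{Future directions in locally compact groups: a tentative problem list}, in: New directions in locally compact groups, Cambridge Univ. Press, 2018; arXiv:1801.05187.

\bibitem{Furstenberg}
H.~Furstenberg, \emph{Boundary theory and stochastic processes on homogeneous spaces}, Proc. Sympos. Pure Math. \textbf{26}, Amer. Math. Soc., 1973, 193--229.

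\bibitem{Hall}
P.~Hall, \emph{Wreath powers and characteristically simple groups}, Proc. Cambridge Philos. Soc. \textbf{58} (1962), 170--184.

\bibitem{KK}
M.~Kalantar and M.~Kennedy, \emph{Boundaries of reduced $\mathrm{C}^*$-algebras of discrete groups}, J. Reine Angew. Math. \textbf{727} (2017), 247--267.

\bibitem{Kassabov}
M.~Kassabov, \emph{Symmetric groups and expander graphs}, Invent. Math. \textbf{170} (2007), 327--354.

\bibitem{KKLRU}
M.~Kennedy, S.-J.~Kim, X.~Li, S.~Raum, and D.~Ursu, \emph{The ideal intersection property for essential groupoid $\mathrm{C}^*$-algebras}, preprint, 2021.

\bibitem{LBT}
A.~Le Boudec and T.~Tsankov, \emph{Continuity of the stabilizer map and irreducible extensions}, preprint, 2023.

\bibitem{NN}
B.~H.~Neumann and H.~Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. \textbf{34} (1959), 465--479.

\bibitem{Wesolek}
P.~Wesolek, \emph{A note on relative amenability}, Groups Geom. Dyn. \textbf{11} (2017), 95--104.

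\end{thebibliography}

\end{document}
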